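\documentclass{amsart}

\usepackage{amssymb}


\numberwithin{equation}{section}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\R}{{\mathbb R}}
\newcommand{\s}{{\mathbb S}}
\newcommand{\hau}{{\mathcal H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{{\rm id}}
\renewcommand{\phi}{\varphi}

\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}

\title{Convex bodies of constant section and constant brightness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A convex body in $\R^n$ has constant section if its intersections with
the hyperplanes through the origin all have the same volume, and constant
brightness if its orthogonal projections to these hyperplanes all have the
same volume. Neither property alone forces the body to be a ball. We prove
that the two together do, as soon as $n$ exceeds an absolute constant. No
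symmetry or smoothness is assumed, and the two volumes are not required to
agree. In every dimension $n\ge3$ we reach the same conclusion when the
extreme values $r\le R$ of the radial function satisfy
$(R/r)^{n-1}\le(n-1)^{1/3}$. In particular, up to dilation the ball is an
isolated solution in every dimension.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

Suppose that every hyperplane through the origin cuts a convex body
$K\subset\R^n$, $n\ge3$, in a set of the same volume, and that the shadows
of $K$ on these hyperplanes also have a common volume, possibly a larger
one. Is $K$ necessarily a Euclidean ball?

Bodies with the first property are said to have {\em constant section},
and bodies with the second have {\em constant brightness}. Each class
contains many bodies other than balls; for the second this goes back to
Blaschke (see \cite{Gardner}). The question is the version for central
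sections of a problem of Bonnesen \cite[p.~51]{BF}, which pairs brightness
with the largest section in each direction. For this group of problems we
refer to \cite[Chapter~8]{Gardner}, to the surveys \cite{ANRY},
\cite{RYZ}, and to the counterexamples of Nazarov, Ryabogin and Zvavitch
\cite{NRZ1}, \cite{NRZ2} on maximal sections. The answer to our question
is easily seen to be yes if $K$ is symmetric in the origin, or if the two
volumes are equal. To our knowledge, apart from such cases and from bodies
with rotational symmetry, it has been open in every dimension, even for
smooth bodies close to a ball.

More is known about Nakajima's problem, in which constant width takes the
place of constant section.

\begin{thm}[\cite{Howard}, \cite{HH}]\label{ThmKnown}
Let $k=2$, or let $2\le k<(n+1)/2$. A body of constant width in $\R^n$,
$n\ge3$, whose $k$-dimensional projections all have the same volume is a
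Euclidean ball.
\end{thm}

Further pairs of projection functions are treated in \cite{Hug}. We adapt
the method of Howard and Hug \cite{HH} to a pair made of one section
function and one projection function. This answers the question in all but
finitely many dimensions.

\begin{thm}\label{ThmLarge}
There is an absolute constant $n_0$ such that, for $n\ge n_0$, every convex
body in $\R^n$ of constant section and constant brightness is a Euclidean
ball centered at the origin.
\end{thm}

In the remaining dimensions we obtain the same answer in an explicit
neighborhood of the ball.

\begin{thm}\label{ThmAll}
Let $n\ge3$, and let $K\subset\R^n$ be a convex body of constant section
and constant brightness. Let $r$ and $R$ be the minimum and the maximum of
its radial function. If
$$
(R/r)^{n-1}\le (n-1)^{1/3},
$$
then $K$ is a Euclidean ball centered at the origin.
\end{thm}

The hypothesis involves no derivatives of the boundary. In $\R^3$ it
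allows $R$ to exceed $r$ by twelve percent. Note that linearization at the
ball gives no information here: for every smooth odd function $\phi$, the
body with radial function $1+\eps\phi$ satisfies both conditions up to an
error of order $\eps^2$. Perturbations of this kind are used in
\cite{Zvavitch} to construct counterexamples to a volume comparison
problem. By applying a linear map, one can restate both theorems for bodies
whose section and brightness functions are proportional to those of a
centered ellipsoid.

We take the following plan from \cite{HH}. The integral conditions are
turned into identities between Aleksandrov second derivatives at opposite
points, and singular parts are excluded by positivity. A convexity
inequality for the eigenvalues then bounds the ratio of the two constants
from one side, while a global inequality bounds it from the other. The new
difficulty is that ``opposite'' has two meanings. Constant section relates
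the two ends of a chord through the origin, whereas constant brightness
relates two points with parallel tangent planes, so the argument does not
close up on a single pair of points. We follow the quantity
$\log(f/h^{n-1})$, where $f$ is the curvature function and $h$ the support
function, through both pairings. If the ratio of brightness to section is
$1+c$, this shows, roughly speaking, that the quantity is of order at most
$\sqrt c$. On the other hand, Poincar\'e's inequality bounds $c$ by a
multiple of its square divided by $n-1$.

Our results fall short of a solution in all dimensions. The constant $n_0$
is effective but very large. For $3\le n<n_0$, and in particular in $\R^3$,
bodies outside the range of Theorem~\ref{ThmAll} are not covered. We also
make no claim about bodies of constant brightness whose maximal sections
have constant volume.

\section{Preliminaries}\label{sec:prelim}

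A convex body is a compact convex set with interior points. Throughout,
$m=n-1$ and $\sigma$ is the rotation invariant probability measure on the
unit sphere $\s^m$. The spherical gradient, Hessian and Laplacian are
$\nabla$, $\nabla^2$ and $\Delta$, and $t_\pm=\max\{\pm t,0\}$. We write
$\rho$ and $h$ for the radial and support functions of $K$, and
$S_m(K,\cdot)$ for its surface area measure.

The spherical Radon transform is injective on even functions, and the
cosine transform is injective on even measures (see
\cite[Appendix~C]{Gardner}). Hence a body $K$ containing the origin has
constant section if and only if $\rho(u)^m+\rho(-u)^m$ is constant almost
everywhere. It has constant brightness if and only if
$S_m(K,\cdot)+S_m(-K,\cdot)$ is a multiple of $\sigma$. A body with both
properties has the origin in its interior. Indeed, if the origin were
outside, some sections would be empty. If it were on the boundary, then
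$\rho$ would vanish on an open hemisphere, so $K$ would be a half ball and
$S_m(K,\cdot)$ would have an atom.

By Aleksandrov's theorem, $h$ has a second derivative $d^2h(v)$ at almost
every $v\in\s^m$. If $S_m(K,\cdot)$ is absolutely continuous with respect
to $\hau^m$, its density is $\det(d^2h(v)\vert v^\perp)$; see
\cite[Section~2]{HH} and \cite{Schneider}.

The first positive eigenvalue of $-\Delta$ on $\s^m$ is $m$. If $\phi\ge0$
is Lipschitz and $\phi(u)\phi(-u)=0$ for all $u$, then Poincar\'e's
inequality for the odd function $\phi(u)-\phi(-u)$ gives
\begin{equation}\label{poincare}
m\int\phi^2\,d\sigma\le\int|\nabla\phi|^2\,d\sigma .
\end{equation}

The first lemma says that the support function is rarely much smaller than
the typical value of the radial function.

\begin{lemma}\label{tail}
Let $m\ge4$, and let $K$ be a convex body with the origin in its interior.
Put $U=\{u\in\s^m:\rho(u)^m<1/4\}$, and suppose that $\sigma(U)\le1/2$.
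Then $\{h^m<1/4\}\subseteq U$ and
$$
\int_{\{h^m<1/4\}}h^{-m/2}\,d\sigma\le6\,\sigma(U).
$$
\end{lemma}

\begin{proof}
Let $0\le t<\pi/2$, $\eps=\cos^mt$ and $V=\{h^m<\eps/4\}$. Since
$\rho(u)\la u,v\ra\le h(v)$, every point within spherical distance $t$ of a
point of $V$ lies in $U$. For $t=0$ this is the asserted inclusion.

Suppose that $V$ has the measure of a cap of radius $\alpha>0$. By the
isoperimetric inequality on the sphere (see \cite{MS}), its
$t$-neighborhood has at least the measure of a cap of radius $\alpha+t$.
Hence so does $U$, and in particular $\alpha+t\le\pi/2$. For
$0\le y\le\alpha$ we therefore have $\sin y\le\sin(y+t)\cos t$.
Integrating the $(m-1)$st power of this inequality, we obtain
$$
\sigma(V)\le\cos^{m-1}t\;\sigma(U)\le\eps^{3/4}\sigma(U).
$$
Thus the integral of $(4h^m)^{-1/2}$ over $\{h^m<1/4\}$ is at most
$(1+\int_1^\infty y^{-3/2}\,dy)\,\sigma(U)=3\,\sigma(U)$.
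\end{proof}

We shall also use two elementary lemmas, one for each theorem.

\begin{lemma}\label{elem1}
Let $0<\delta\le1/2$, $\delta\le t<1$ and $0\le a_0\le a$. Then
$$
te^a+(1-t)e^{-at/(1-t)}\ge1+\frac{\delta a_0^2}{2(1-\delta)}.
$$
\end{lemma}

\begin{proof}
Put $b=at/(1-t)$. The partial derivatives of the left side with respect to
$a$ and $t$ are $t(e^a-e^{-b})$ and $e^{-b}(e^{a+b}-1-a-b)$. Both are
nonnegative, so we may take $t=\delta$ and $a=a_0$. Then $b\le a$. Apply
$e^y\ge1+y+y^2/2+y^3/6$ to both exponentials. The linear terms cancel, the
quadratic terms add up to $ta^2/(2(1-t))$, and the cubic terms add up to
$ta(a^2-b^2)/6\ge0$.
\end{proof}

\begin{lemma}\label{elem2}
Let $p\ge4$. Then
\begin{equation}\label{elemk}
k\log^p(1/k)\ge(1-k)^p\qquad\text{for }2/p\le k\le1 .
\end{equation}
Moreover, there is a constant $C_p$ such that, for all $\lambda\in\R$ and
$\eps\ge0$,
\begin{equation}\label{elemY}
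\tfrac12e^\lambda\lambda_+^{p+1}+e^\lambda\lambda_+^p
-(e^\lambda-1-\eps)_+^p\le C_p\min\{\eps^{(p+1)/2},\eps^{3/2}\}.
\end{equation}
\end{lemma}

\begin{proof}
We have $\log(1/k)\ge(1-k)(1+(1-k)/2)$ and
$(1+(1-k)/2)^p\ge1+p(1-k)/2\ge1/k$. This proves \eqref{elemk}.

In \eqref{elemY} we may assume that $\lambda>0$. Put $Y=e^\lambda$ and
$y=Y-1$. From $\lambda\le y/\sqrt Y$ and $p\ge4$ we get
$Y\lambda^p\le y^p/Y$ and $Y\lambda^{p+1}\le y^{p+1}/Y$. By convexity,
$(y-\eps)_+^p\ge y^p-p\eps y^{p-1}$. Hence the left side of \eqref{elemY}
is at most
$$
y^{p-1}\Bigl(p\eps-\frac{y^2}{2Y}\Bigr).
$$
We may therefore assume that $y^2<2p\eps(1+y)$, so that
$y\le4p\max\{\sqrt\eps,\eps\}$. If $\eps\le1$, the last display is at most
$C_p\eps^{(p+1)/2}$. If $\eps>1$, we use instead that
$Y\lambda^{p+1}+Y\lambda^p$ is bounded by a multiple of $Y^{3/2}$, and
hence by $C_p\eps^{3/2}$.
\end{proof}

\section{Proofs}

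Let $K$ have constant section and constant brightness. After a dilation,
the function $A=\rho^m$ satisfies
\begin{equation}\label{sec}
A(u)+A(-u)=1 .
\end{equation}
In particular, $r^m+R^m=1$, and $K$ lies in the open unit ball. The measure
$S_m(K,\cdot)$ is dominated by a multiple of $\hau^m$. It therefore has a
density $f$ with respect to $\hau^m$, and for some constant $c$
\begin{equation}\label{bright}
f(v)+f(-v)=1+c
\end{equation}
almost everywhere. Comparing the surface areas of $K$ and the unit ball, we
get $c\le1$, and so $f\le2$.

Let $g$ be the gauge function of $K$, so that $g=1/\rho$ on $\s^m$. As $g$
is convex, the extension $(|x|/g(x))^m$ of $A$ is locally semiconcave away
from the origin. By \eqref{sec} it is locally semiconvex as well, and hence
of class $C^{1,1}$ (see \cite[Section~3.3]{CS}). Thus $\partial K$ is of
class $C^{1,1}$, and its Gauss map is Lipschitz.

For $x\in\partial K$ let $u=x/|x|$, let $v$ be the outer unit normal at
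$x$, and let $\gamma<\pi/2$ be the angle between them. The Gauss map sends
null sets to null sets. Since $S_m(K,\cdot)$ is absolutely continuous,
preimages of null sets are null too, and almost every $v$ is the normal at
exactly one point. Up to null sets we may therefore use $x$, $u$ or $v$ as
the variable, and ``almost everywhere'' means the same for all three. We
abbreviate $d\sigma(u)$ and $d\sigma(v)$ to $du$ and $dv$. If $\mu$ is the
area measure on $\partial K$ divided by $\hau^m(\s^m)$, then
\begin{equation}\label{measures}
d\mu=A\sec\gamma\,du=f\,dv,\qquad \mu(\partial K)=\frac{1+c}2\le1 .
\end{equation}

We regard $A=A(u)$, $f=f(v)$ and
$$
s=\tan\gamma=\frac{|\nabla A|}{mA},\qquad
H=h(v)^m=A\cos^m\gamma,\qquad \lambda=\log\frac fH
$$
as functions of $x$. Derivatives of $A$ are always taken with respect to
$u$. A prime denotes the value of a function at the boundary point in
direction $-u$, and a star denotes its value at the boundary point with
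normal $-v$. The first operation preserves $du$ and the second preserves
$dv$. From \eqref{sec}, \eqref{bright} and $h\ge\rho$ we have
\begin{equation}\label{basic}
A+A'=1,\qquad f+f^*=1+c,\qquad r^m\le H\le A,\qquad H+H^*\ge1 .
\end{equation}

Now let $x$ be a point at which $g$ and the Gauss map have the derivatives
used below, and such that $d^2h(v)$ exists. This holds almost everywhere.
The derivative of the Gauss map at $x$ and $d^2h(v)\vert v^\perp$ are
inverse to each other, so the Gauss curvature at $x$ is $1/f$. Since
$g=A^{-1/m}$ on the sphere, the positive semidefinite map
$N=\rho(u)\,d^2g(u)\vert u^\perp$ is given by
\begin{equation}\label{N}
N=\id-\frac{\nabla^2A}{mA}+n\,\frac{\nabla A\otimes\nabla A}{m^2A^2}.
\end{equation}
The second fundamental form of $\partial K=\{g=1\}$ at $x$ is the
restriction of $h(v)\,d^2g(x)$ to $v^\perp$. Here
$d^2g(x)=d^2g(u)/\rho(u)$ annihilates $u$, and the orthogonal projection
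from $v^\perp$ to $u^\perp$ has Jacobian $\cos\gamma$. Hence
$1/f=HA^{-2}\cos^2\gamma\,\det N$, that is,
\begin{equation}\label{det}
\det N=e^{-\lambda}(1+s^2)^n .
\end{equation}

By \eqref{sec}, the Hessians of $A$ at $u$ and at $-u$ are negatives of
each other on $u^\perp$, while $\nabla A\otimes\nabla A$ is the same at
both points. We arrive at the identity
\begin{equation}\label{antipodal}
AN+A'N'=\id+n\,\frac{\nabla A\otimes\nabla A}{m^2AA'},
\end{equation}
which plays the role that the constant width relation has in \cite{HH}.

Take the trace in \eqref{N}. The inequality between the arithmetic and
geometric means of the eigenvalues, \eqref{det} and Bernoulli's inequality
give
$$
m+ns^2-\frac{\Delta A}{mA}\ge m\,e^{-\lambda/m}(1+s^2)^{n/m}
\ge\Bigl(1-\frac\lambda m\Bigr)(m+ns^2).
$$
Thus $\Delta A\le m\omega\lambda$, where $\omega=A(1+ns^2/m)$. Since
$\Delta A$ is odd, it follows that $\omega\lambda+\omega'\lambda'\ge0$, and
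so $\omega\lambda_-\le\omega'\lambda'_+$. Put
$$
\theta=\frac{2n}{m^2},\qquad Z=H^{-\theta}\lambda_+ .
$$
The function $Z$ is bounded, because $f\le2$ and $H\ge r^m$. We have
$$
A\sec\gamma\le\omega\le A(1+s^2)^{n/m}=A^{1+\theta}H^{-\theta}.
$$
Therefore, almost everywhere,
\begin{equation}\label{pde}
\Delta A\le mA^{1+\theta}Z
\end{equation}
and
\begin{equation}\label{key}
\frac{A\sec\gamma}{(1-A)^{1+\theta}}\,\lambda_-\le Z' .
\end{equation}

It remains to express $c$ through $A$. Define
$$
\psi=(1-2A)_+,\qquad G=\Bigl(\log\frac{1-A}A\Bigr)_+,\qquad
J=\int_{\{A<1/2\}}\frac{|\nabla A|^2}{A(1-A)}\,du .
$$
By \eqref{measures} and \eqref{sec},
\begin{equation}\label{c}
0\le c=2\int A(\sec\gamma-1)\,du\le\int As^2\,du=\frac J{m^2}.
\end{equation}
If $c=0$, then $\nabla A=0$, and $K$ is a ball centered at the origin. So
in both theorems we have to show that $c=0$. Integration by parts and
\eqref{poincare} give, respectively,
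\begin{equation}\label{J}
J=\int G\,\Delta A\,du
\qquad\text{and}\qquad
m\int\psi^2\,du\le4\int_{\{A<1/2\}}|\nabla A|^2\,du\le J .
\end{equation}

\bigskip

{\bf Proof of Theorem \ref{ThmAll}.}\ Let $M$ be the essential supremum of
$Z$. We have $AG\le\psi$, and both functions vanish outside the set
$\{A<1/2\}$, which has measure at most $1/2$. By \eqref{pde} and \eqref{J},
$$
J\le2^{-\theta}mM\int\psi\,du\le2^{-\theta}mM\Bigl(\frac J{2m}\Bigr)^{1/2}.
$$
Together with \eqref{c} this yields
\begin{equation}\label{upper}
c\le\frac{4^{-\theta}M^2}{2m}.
\end{equation}

Assume that $c>0$, so that $M>0$. From \eqref{key} and $A\ge H$ we get
$\lambda_-\le M(1-H)^{1+\theta}/H$. We use this at the point with normal
$-v$. As $H^*\ge1-H$, we obtain
$$
1+c=He^\lambda+H^*e^{\lambda^*}
\ge He^\lambda+(1-H)\exp\Bigl(-\frac{MH^{1+\theta}}{1-H}\Bigr)
$$
almost everywhere. Put $\delta=r^m\le1/2$. Choose a sequence of points at
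which this inequality holds, along which $Z\to M$ and
$H\to t\in[\delta,1-\delta]$. Then $\lambda\to Mt^\theta$. Lemma~\ref{elem1},
with $a=Mt^\theta$ and $a_0=M\delta^\theta$, shows that
\begin{equation}\label{lower}
c\ge\frac{\delta^{1+2\theta}M^2}{2(1-\delta)}.
\end{equation}
In terms of $Q=(R/r)^m=(1-\delta)/\delta$, the estimates \eqref{upper} and
\eqref{lower} imply
$$
m\le Q\Bigl(\frac{1+Q}2\Bigr)^{2\theta}.
$$
By hypothesis $1\le Q\le m^{1/3}$. If $m\ge3$, then $2\theta\le16/9$, and
the right side is at most $m^{25/27}<m$. If $m=2$, then $2\theta=3$, and
the right side is at most $1.26\cdot1.13^3<2$. In both cases we have a
contradiction. \qed

\bigskip

{\bf Proof of Theorem \ref{ThmLarge}.}\ The bound \eqref{lower} is of no
use when $r^m$ is very small. We shall replace the supremum of $Z$ by a
high moment, so that the directions in which $H$ is small can be handled by
Lemma~\ref{tail}. Let $m\ge4$, and let $U$ be as in that lemma; by
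\eqref{sec} we have $\sigma(U)\le1/2$. The letter $C$ stands for absolute
constants, which may change from one occurrence to the next.

\medskip

(a) {\em We have $r\ge1/100$.} We may suppose that $r\le1/4$. Choose $u_0$
with $\rho(u_0)=r$. The ball of radius $r$ about the origin touches
$\partial K$ from inside at $ru_0$, so $\la x,u_0\ra\le r$ on $K$. If
$\la u,u_0\ra=2r$, then $\rho(u)\le1/2$, and hence $\rho(-u)\ge1/2$ by
\eqref{sec}. The convex hull of the corresponding points $-u/2$ lies in
$K$. It contains an $m$-dimensional ball of radius $2/5$ in the hyperplane
$\la x,u_0\ra=-r$.

Over this ball, the part of $\partial K$ facing $u_0$ is the graph of a
concave function with values in $[-r,r]$. Over the concentric ball of
radius $1/5$ its slope is thus at most $10r$. Let $\kappa_m$ be the volume
of the $m$-dimensional unit ball. This smaller piece of $\partial K$ has
area at least $\kappa_m5^{-m}$, and its normals fill a set of area at most
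$\kappa_m(10r)^m$. Since $f\le2$, we get $5^{-m}\le2(10r)^m$, and the claim
follows.

As $r\le h$ and $\rho\le1$, we conclude that $1+s^2\le10^4$ and
$1\le H^{-\theta}\le10^6$. In particular, \eqref{pde} gives
\begin{equation}\label{pde2}
\Delta A\le CmA\lambda_+ .
\end{equation}

\medskip

(b) {\em For every $q\ge2$ we have}
\begin{equation}\label{energy}
c\le\frac Cm\int\lambda_+^2\,d\mu,\qquad c\le\frac Cm,\qquad
\sigma(U)\le(Cq)^q\int\lambda_+^q\,d\mu .
\end{equation}
The inequality $\log y\le(y-1)/\sqrt y$ for $y\ge1$ shows that
$\sqrt A\,G\le\sqrt2\,\psi$. By \eqref{J}, \eqref{pde2}, \eqref{measures}
and the Cauchy--Schwarz inequality,
$$
J\le Cm\Bigl(\int\psi^2\,du\Bigr)^{1/2}\Bigl(\int A\lambda_+^2\,du\Bigr)^{1/2}
\le C\sqrt{mJ}\,\Bigl(\int\lambda_+^2\,d\mu\Bigr)^{1/2}.
$$
With \eqref{c} this gives the first assertion. The second follows from it,
since by Lemma~\ref{tail}
$$
\int\lambda_+^2\,d\mu\le2\int\log^2(2/H)\,dv\le C\int H^{-1/2}\,dv\le C .
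$$
For the third we test \eqref{pde2} with a power of $\psi$, as is standard
for elliptic inequalities. By \eqref{poincare} applied to $\psi^{q/2}$,
$$
\frac mq\int\psi^q\,du\le\frac{2(q-1)}{q^2}\int|\nabla\psi^{q/2}|^2\,du
=\int\psi^{q-1}\Delta A\,du\le Cm\int\psi^{q-1}A\lambda_+\,du .
$$
H\"older's inequality and $A^q\le A$ now give
$\int\psi^q\,du\le(Cq)^q\int\lambda_+^q\,d\mu$. Finally, $\psi>1/2$ on $U$.

\medskip

(c) {\em There is an absolute constant $C_0$ such that $\lambda\ge-C_0$
almost everywhere on $\{H\ge1/m\}$.} Put $\tau=|\nabla A|^2/(m^2AA')$, so
that $As^2=A'\tau$ and $A's'^2=A\tau$. The function $\log\det$ is concave
on positive definite maps. Hence \eqref{antipodal} and \eqref{det} imply
$$
A\bigl(n\log(1+s^2)-\lambda\bigr)+A'\bigl(n\log(1+s'^2)-\lambda'\bigr)
\le\log(1+n\tau).
$$
From $f'\le1+c$ we get $\lambda'\le c-\log A'+\frac n2\log(1+s'^2)$.
Moreover, $-A'\log A'\le A$, and $c\le C/m\le CA$ on the set under
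consideration. Therefore
\begin{equation}\label{logdet}
-A\lambda\le CA+\log(1+n\tau)-nA\log(1+s^2)-\frac n2A'\log(1+s'^2).
\end{equation}

Suppose that $A\ge1/2$. By (a) we have $\log(1+s^2)\ge10^{-4}s^2$, and
likewise for $s'$. The last three terms of \eqref{logdet} thus add up to at
most $\log(1+n\tau)-10^{-4}n\tau/2\le C$. Hence $-\lambda\le C$.

Suppose that $A<1/2$. Since $1+s^2=(A/H)^{2/m}\le m^{2/m}$, we have
$ns^4\le C$, and so
$$
nA\log(1+s^2)\ge nAs^2-CA=A'n\tau-CA .
$$
For all $y\ge0$ we have $\log(1+y)-A'y\le-\log A'\le2A$. Taking $y=n\tau$
and dropping the last term of \eqref{logdet}, we again get $-\lambda\le C$.

\medskip

From now on we fix $p=\max\{4,2e^{C_0}\}$, which is an absolute constant,
and we put $w=H^{-p\theta}$. By (a), $1\le w\le C$.

\medskip

(d) {\em We have}
\begin{equation}\label{main}
\int wH\Bigl[\Bigl(e^\lambda-1-\frac cH\Bigr)_+^p-e^\lambda\lambda_+^p\Bigr]dv
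\le\frac Cm\,\sigma(U).
\end{equation}
The function $\chi(t)=t^{p-1}(1-t)^{1-p-p\theta}$ is increasing on $(0,1)$.
Raise \eqref{key} to the power $p$ and multiply by $A'=1-A$. Using $H\le A$
and $\sec\gamma\ge1$, we find
$$
A\sec\gamma\;\chi(H)\lambda_-^p\le A\sec^p\gamma\;\chi(A)\lambda_-^p\le A'Z'^p .
$$
Integration with respect to $du$ gives
$\int\chi(H)\lambda_-^p\,d\mu\le\int Z^p\,d\mu$. We rewrite both sides as
integrals with respect to $dv$, and replace $v$ by $-v$ on the left:
\begin{equation}\label{transfer}
\int f^*\chi(H^*)(\lambda^*_-)^p\,dv\le\int wHe^\lambda\lambda_+^p\,dv .
\end{equation}

Put $k=f^*/(1-H)$. By \eqref{basic},
\begin{equation}\label{k}
k\ge e^{\lambda^*}\qquad\text{and}\qquad
e^\lambda-1-\frac cH=\frac{(1-k)(1-H)}H .
\end{equation}
On the set $\{H^*\ge1/m\}$ we claim that
\begin{equation}\label{pointwise}
f^*\chi(H^*)(\lambda_-^*)^p\ge wH\Bigl(e^\lambda-1-\frac cH\Bigr)_+^p .
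\end{equation}
If $k\ge1$, the right side vanishes. If $k<1$, then
$\lambda^*_-\ge\log(1/k)$, and (c) gives $k\ge e^{-C_0}\ge2/p$. Since
$\chi(H^*)\ge\chi(1-H)$, it follows from \eqref{elemk} that the left side
of \eqref{pointwise} is at least
$$
wH^{1-p}(1-H)^p\,k\log^p(1/k)\ge wH^{1-p}(1-H)^p(1-k)^p .
$$
By \eqref{k}, this is the right side of \eqref{pointwise}.

The remaining set $\{H^*<1/m\}$ has $dv$-measure at most $\sigma(U)$, by
the inclusion in Lemma~\ref{tail}. There $H>1-1/m$, so by \eqref{k} the
right side of \eqref{pointwise} is at most $w(2/m)^p\le C/m$. Combining
these estimates with \eqref{transfer}, we obtain \eqref{main}.

\medskip

(e) {\em Conclusion.} Let
$$
I=\int\lambda_+^{p+1}\,d\mu=\int He^\lambda\lambda_+^{p+1}\,dv ,
$$
which is finite because $\lambda_+$ is bounded. Apply \eqref{elemY} with
$\eps=c/H$, multiply by $wH$, and integrate with respect to $dv$. By
\eqref{main} and $1\le w\le C$,
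$$
\frac I2\le\frac Cm\,\sigma(U)
+C\int H\min\Bigl\{\Bigl(\frac cH\Bigr)^{(p+1)/2},
\Bigl(\frac cH\Bigr)^{3/2}\Bigr\}\,dv .
$$
Where $H\ge1/4$ we use the first entry of the minimum. Where $H<1/4$ we use
the second entry and Lemma~\ref{tail}. The result is
$$
I\le C\Bigl(\frac1m+c^{3/2}\Bigr)\sigma(U)+Cc^{(p+1)/2}.
$$
By \eqref{energy} with $q=p+1$, we have $\sigma(U)\le CI$ and $c\le C/m$.
Since $\mu(\partial K)\le1$, the first estimate in \eqref{energy} and
H\"older's inequality also give $c\le Cm^{-1}I^{2/(p+1)}$. Hence
$$
I\le\frac Cm\,I .
$$
As soon as $m$ exceeds this last constant, $I=0$, and therefore $c=0$. So
$K$ is a ball centered at the origin. \qed

\end{document}
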